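\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\epsilon{\varepsilon}
\def\ge{\geqslant}
\def\le{\leqslant}
\DeclareMathOperator{\agm}{agm}
\DeclareMathOperator{\lcm}{lcm}

\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Note}[Proposition]{Note}

\title{Digit extraction in every base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a digit extraction algorithm which needs no formula adapted to the base. For every integer $b\ge 2$ and every $\epsilon>0$ it approximates $b^n\pi$ modulo $1$ in time $O(n^{1+\epsilon})$ and in space polylogarithmic in $n$. In base $10$, the published algorithms using this little memory take time $n^{2-o(1)}$.

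The same bounds hold for $\mathrm e$, for algebraic numbers and, more generally, throughout an algebraically closed field of constants which is stable under $\exp$ and $\log$. Up to the factor $n^\epsilon$ in the running time, this answers questions of Bailey, Borwein and Plouffe.

The method shares with dyadic factorial expansions the idea of spreading out a pole. A pole of high order at one prime is exchanged for poles of lower order at the primes of a rising factorial, and the exchange is repeated at a sequence of decreasing scales.
\end{abstract}

\maketitle

\section{Introduction}
A {\em digit extraction} algorithm for a real number $\alpha$ in base $b$ approximates
\begin{equation}\label{eq:frac}
b^n\alpha \pmod 1
\end{equation}
using far less memory than the first $n$ digits of $\alpha$ would occupy. The classical example comes from the formula of Bailey, Borwein and Plouffe \cite{BBP},
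\begin{equation}\label{eq:BBP}
\pi=\sum_{k=0}^\infty\frac1{16^k}\left(\frac4{8k+1}-\frac2{8k+4}-\frac1{8k+5}-\frac1{8k+6}\right).
\end{equation}
After multiplication by $16^n$, the terms with $k\le n$ are fractions with small denominators, and they can be reduced modulo $1$ one at a time. This takes time $n(\log n)^{O(1)}$ and space $(\log n)^{O(1)}$, the bounds which define the class $\mathrm{SC}^*$ of \cite{BBP}.

The authors of \cite{BBP} asked whether the same can be done for the decimal digits of $\pi$, and for $\mathrm e$ or $\sqrt2$ in any base. A natural family of decimal analogues of \eqref{eq:BBP} was ruled out in \cite{BBG}, and the question for $\pi$ is recalled as open in \cite{Zudilin}.

\subsection{Drawbacks of the known methods}
Without a formula adapted to the base, small memory has so far meant essentially quadratic time, or worse. For the decimal digits of $\pi$, Plouffe \cite{Plouffe} obtained time $O(n^3\log^3n)$, Bellard \cite{Bellard} $O(n^2)$, and Gourdon \cite{Gourdon} $O(n^2\log\log n/\log^2n)$. With $S$ bits of memory, Gourdon's method takes time $n^2/S$, up to logarithmic factors. The bits of $\pi$ and of algebraic numbers are known to be computable in logarithmic space \cite{Yap,DP} (see also \cite{ABKM}), but these results come with no subquadratic time bound.

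The work closest to ours is due to Croot \cite{Croot}. For an $n$-digit {\em integer} given by a short sequence of additions, subtractions and multiplications, he extracts digits in time $n(\log n)^{O(1)}$ and space $n^{2/3}(\log n)^{O(1)}$. He replaces a large denominator by many smaller ones, once.

We obtain time $O(n^{1+\epsilon})$ together with polylogarithmic space, in every base, both for such integers and for $\pi$, $\mathrm e$, $\sqrt2$, $\log 2$ and all other elementary constants.

The idea of spreading out a pole is suggested by the construction of O.~Costin and R.\,D.~Costin \cite{CC}. The truncations of a series in $1/x$ have a single pole of growing order. In \cite{CC} such a series is replaced by geometrically convergent factorial series, one for each dyadic scale, so that the pole is spread along a ray. The scales are produced by a telescoping identity, which is equivalent to the logarithmic derivative of
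\begin{equation}\label{eq:dyadic}
(1-x)\prod_{j=0}^{J-1}\bigl(1+x^{2^j}\bigr)=1-x^{2^J}.
\end{equation}
We spread out the poles of rational numbers, with primes playing the role of poles. A factorial denominator supplies the new poles and a geometrically small remainder, and \eqref{eq:dyadic} supplies the new numerators. The analytic theorems of \cite{CC} are not needed. The main ingredient, which allows the step to be repeated, is a way of making a numerator small without writing it down.

\subsection{Organization of the paper}
In \S\ref{Pi} we state the result for the classical constants and illustrate the method on an example. The splitting identity is proved in \S\ref{Split}, and the reduction of numerators in \S\ref{Height}. They are combined in \S\ref{Int} into an algorithm for integers.

In \S\ref{Rapid} we pass to a general class of real numbers, which we call rapid. The effect of long runs of equal digits is dealt with in \S\ref{Exact}. In \S\ref{Elem} we show that all elementary constants are rapid. Two routine facts are collected in the Appendix.

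\section{The digits of $\pi$, $\mathrm e$ and $\sqrt2$}\label{Pi}
Time and space are those of a multitape Turing machine. A quantity is {\em polylogarithmic} if it is $O((\log n)^C)$ for some $C$ independent of $n$. All constants, $C$ included, may depend on $\epsilon$ and on the other fixed data, and we always assume that $n$ is large enough. To {\em compute $x$ modulo $q$ within $\delta$} is to produce a rational $y$ with $\operatorname{dist}(x-y,q\ZZ)\le\delta$. For integers, $x\bmod w$ denotes the remainder in $\{0,\dots,w-1\}$.

\begin{Theorem}\label{T1}
Let $\alpha$ be $\pi$, $\mathrm e$ or a real irrational algebraic number. Fix integers $b\ge2$, $a\ge1$ and a real $\epsilon>0$.

(i) A deterministic algorithm computes $b^n\alpha$ modulo $1$ within $2^{-(\log n)^a}$, in time $O(n^{1+\epsilon})$ and polylogarithmic space.

(ii) A randomized algorithm with the same bounds returns the $n$th digit $\lfloor b^n\alpha\rfloor\bmod b$, with probability of error at most $1/n$.
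\end{Theorem}
The proof is completed at the end of \S\ref{Elem}.

\begin{Note}
(i) Part (i) is digit extraction in the sense of \cite{BBP}. It determines a block of digits unless that block is followed by a long run of the digit $0$ or of the digit $b-1$. Part (ii) has no such exception.

(ii) The space bound is the one in the definition of $\mathrm{SC}^*$, but the time bound has $n^\epsilon$ in place of a power of $\log n$. We do not prove membership in $\mathrm{SC}^*$ in that strict sense. The exponent of $\log n$ in our space bound grows very quickly as $\epsilon\to0$, and we make no claim of practical efficiency.
\end{Note}

To see the method, suppose we want $X/2^k$ modulo $1$, where $X=3^n$ and $k$ is comparable to $n$. Partial fractions can move the pole at $2$ to other primes. For instance, from $35\cdot 3\equiv1\pmod 8$ one gets
$$\frac38\equiv\frac45+\frac47+\frac1{8\cdot 35}\pmod 1.$$
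In general, let $M$ be a product of small odd pairwise coprime numbers $v$, and let $X^*\equiv M^KX\pmod{2^k}$. Then, modulo $1$, $X/2^k$ is a sum of fractions with denominators $v^K$, plus the remainder $X^*/(2^kM^K)$.

Neither of the obvious choices of $X^*$ is useful. With $X^*=M^KX$ the remainder is not small, and the least residue has too many bits to be stored. We shall find a third choice, which has only slightly more than $k$ bits and is described by polylogarithmically many arithmetic instructions. The exponent $K$ can then be much smaller than $k$, and the new fractions are of the same kind as the original one. After a bounded number of repetitions all exponents equal $1$, and the fractions can be added one at a time, as with \eqref{eq:BBP}.

\section{Factorial splitting of a pole}\label{Split}
Write $(x)_j=x(x+1)\cdots(x+j-1)$. The general term of a factorial series has the decomposition
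\begin{equation}\label{eq:kernel}
\frac{m!}{(x)_{m+1}}=\sum_{j=0}^m\binom mj\frac{(-1)^j}{x+j}.
\end{equation}
Let $m\ge3$. At $x=m+1$ the left side is the reciprocal of the integer
$$F_m=(2m+1)\binom{2m}m,\qquad 4^m\le F_m\le 8^m.$$
By \eqref{eq:kernel}, $F_m$ divides $\lcm(m+1,\dots,2m+1)$. Hence every prime power dividing $F_m$ is at most $2m+1$. (This classical property of central binomial coefficients is also the basis of \cite{Plouffe}.)

For a prime $p$, let $M=M(m,p)$ be $F_m$ with all factors $p$ removed. Let $V$ be the set of prime powers which divide $M$ exactly. Since $2m+1\le2^m$,
\begin{equation}\label{eq:M}
M=\prod_{v\in V}v,\qquad 2^m\le M\le8^m,\qquad V\subset\{2,\dots,2m+1\}.
\end{equation}

\begin{Lemma}[Splitting]\label{Lsplit}
Let $w$ be a power of $p$, let $k,K\ge1$, and let $X,X^*$ be integers with $X^*\equiv M^KX\pmod{w^k}$. For $v\in V$ put $U_v=w^k(M/v)^K$, let $u_v\in[0,v)$ be the inverse of $U_v$ modulo $v$, and set
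\begin{equation}\label{eq:Xv}
X_v=-X^*u_v\prod_{j=0}^{J-1}\Bigl(1+(1-u_vU_v)^{2^j}\Bigr),\qquad J=\lceil\log_2K\rceil .
\end{equation}
Then
\begin{equation}\label{eq:split}
\frac X{w^k}\equiv\sum_{v\in V}\frac{X_v}{v^K}+\frac{X^*}{w^kM^K}\pmod1 .
\end{equation}
\end{Lemma}
\begin{proof}
Apply \eqref{eq:dyadic} to $x=1-u_vU_v$, which is a multiple of $v$. This gives $U_vX_v\equiv-X^*\pmod{v^K}$. The claim is that
$$M^KX-X^*-\sum_{v\in V}U_vX_v$$
is divisible by $w^kM^K$. It is divisible by $w^k$, because $M^KX-X^*$ and all the $U_v$ are. It is divisible by $v^K$, because $M^K$, $X^*+U_vX_v$ and the $U_{v'}$ with $v'\ne v$ are. These moduli are pairwise coprime.
\end{proof}

\section{Lowering the height of a program}\label{Height}
A {\em program} of length $s$ is a list of lines $g=1,\dots,s$. Each line is either an {\em input}, which carries a number $x_g$, or an {\em instruction}
$$x_g=x_f\circ x_h,\qquad f,h<g,\quad\circ\in\{+,-,\times\}.$$
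The {\em output} is $x_s$. In an {\em integer program} all inputs are integers. Raising to the power $K$ takes $O(\log 2K)$ instructions.

Suppose that positive integer {\em weights} $\kappa(g)$ are assigned to the inputs. We extend them to all lines by setting $\kappa(g)=\max(\kappa(f),\kappa(h))$ for a sum or a difference, and $\kappa(g)=\kappa(f)+\kappa(h)$ for a product. The auxiliary input $0$ is given weight $1$.

\begin{Lemma}\label{Lweight}
(i) If $|x_g|\le2^{\kappa(g)}$ at the inputs, then $|x_g|\le2^{g\kappa(g)}$ for all $g$.

(ii) If $2^{\kappa(g)}x_g\in\ZZ$ at the inputs, then $2^{\kappa(s)}x_s$ is the output of an integer program whose inputs are these integers, $1$ and $2$. Its length is $O(s(s+\log\kappa_0))$, where $\kappa_0$ is the largest weight of an input.
\end{Lemma}
\begin{proof}
Part (i) is an immediate induction. For (ii), compute $y_g=2^{\kappa(g)}x_g$ line by line. A product becomes $y_g=y_fy_h$, and a sum or difference becomes $y_g=2^{\kappa(g)-\kappa(f)}y_f\pm2^{\kappa(g)-\kappa(h)}y_h$. All weights are at most $2^s\kappa_0$.
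\end{proof}

\subsection{Refining all lines at once}
Fix a program of length $s$ and an integer $d\ge2$. Let $z=(z_g)_{g\le s}$ be any vector of numbers, thought of as an approximation to $(x_g)$. For an instruction $x_g=x_f\circ x_h$, let $r_g=z_g-(z_f\circ z_h)$ be the residual. Define polynomials $P_g(t)=\sum_jp_{g,j}t^j$ by
\begin{equation}\label{eq:P}
P_g=z_g\ \text{ at an input},\qquad P_g=(P_f\circ P_h)+(1-t)r_g\ \text{ at an instruction}.
\end{equation}
By induction, $P_g(0)=z_g$, while $P_g(1)$ is the exact value of line $g$ when the program is run on the input entries of $z$. The {\em refinement} of $z$ is the vector
$$z_g^*=\sum_{j=0}^{d-1}p_{g,j}.$$
It agrees with $z$ at the inputs.

\begin{Lemma}[Refinement]\label{Lref}
(i) The vector $z^*$ is obtained from $z$ and $0$ by $O(sd^2)$ instructions, which depend only on $d$ and on the instructions of the given program. If all the $z_g$ have weight at most $\kappa$, then all the $z_g^*$ have weight at most $ds\kappa$.

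(ii) If the $z_g$ are integers and $N$ divides every $r_g$, then $z_g^*\equiv P_g(1)\pmod{N^d}$.

(iii) If $|z_g|\le A$ and $|r_g|\le(4A)^{-s}\tau$ for all $g$, where $A\ge1$ and $0<\tau\le1$, then $|z_g^*-P_g(1)|\le\tau^d$.
\end{Lemma}
\begin{proof}
(i) The coefficients $p_{g,0}=z_g$ are given, and we do not recompute them. Let $1\le j<d$. At an input, $p_{g,j}=0$. At an instruction we have, according to its type,
\begin{equation}\label{eq:rec}
p_{g,j}=p_{f,j}\pm p_{h,j}-\delta_{j1}r_g\qquad\text{or}\qquad p_{g,j}=\sum_{i=0}^jp_{f,i}\,p_{h,j-i}-\delta_{j1}r_g ,
\end{equation}
where $\delta_{j1}$ is the Kronecker symbol. This takes $O(sd^2)$ instructions in all.

We show by induction on $g$ that $p_{g,j}$ has weight at most $jg\kappa$ for $j\ge1$. The residual $r_g$ has weight at most $2\kappa\le g\kappa$. The terms $p_{f,j}$ and $p_{h,j}$, and the products with $0<i<j$, have weight at most $j(g-1)\kappa$. The products with $i=0$ or $i=j$ have weight at most $\kappa+j(g-1)\kappa\le jg\kappa$. This completes the induction, and the bound for $z^*_g$ follows.

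(ii) The relations \eqref{eq:rec} hold for all $j\ge1$, and show inductively that $N^j$ divides $p_{g,j}$.

(iii) The norm $\|\sum_jq_jt^j\|=\sum_j|q_j|\tau^{-j}$ is submultiplicative. Let $Q_g=P_g-z_g$. Then $Q_g=0$ at an input, and at an instruction
$$Q_g=Q_f\pm Q_h-tr_g\qquad\text{or}\qquad Q_g=z_fQ_h+z_hQ_f+Q_fQ_h-tr_g .$$
We claim that $\|Q_g\|\le(4A)^{g-s}$. Indeed, if this holds for the earlier lines, then $\|Q_f\|$, $\|Q_h\|$ and $\|tr_g\|$ are at most $U=(4A)^{g-1-s}\le1$. Therefore $\|Q_g\|\le2AU+U^2+U\le4AU$. It follows that $\sum_{j\ge d}|p_{g,j}|\le\tau^d\|Q_g\|\le\tau^d$.
\end{proof}

\begin{Note}
The map $z\mapsto z^*$ is the classical iteration of order $d$ of Euler and Schr\"oder \cite{Schroder}, applied to the triangular system formed by the instructions. Running a program on truncated power series goes back to Strassen \cite{Strassen}, and Newton--Hensel lifting of programs is a standard tool, see e.g.\ \cite{GHMMP}. What we need is the comparison of two rates. Each step multiplies the number of correct digits by $d$ and the weight by at most $ds$. The two are nearly equal when $d$ is a large power of $s$.
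\end{Note}

To make this precise, let $\eta$ be the reciprocal of a positive integer and let $1\le k\le n$. Put $d=(2s)^{2/\eta}$, and let $\nu$ be the least positive integer with $d^\nu\ge k$. Then $d^\nu\le dk$ and $s^\nu\le(d^\nu)^{\eta/2}$, so that
\begin{equation}\label{eq:loss}
(ds)^\nu\le k\,d^2n^{\eta/2}.
\end{equation}
If $\eta$ is fixed and $s$ is polylogarithmic, then $d$ and $\nu$ are polylogarithmic too.

\subsection{Reduction modulo a high power}
\begin{Proposition}\label{Pmod}
Fix $a$ and $\eta$. Let $\Pi$ be an integer program of length $s\le(\log n)^a$ with output $Y$, and let $2\le w\le n$ and $1\le k\le n$. There is an integer program $\Pi^*$ of polylogarithmic length whose output $Y^*$ satisfies
$$Y^*\equiv Y\pmod{w^k},\qquad |Y^*|\le2^{kn^\eta}.$$
Each input of $\Pi^*$ is either an integer in $[0,w)$, or has the form $x\bmod w^j$ with $x$ an input of $\Pi$ and $j\le n^2$.

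Given the instructions of $\Pi$ and the residues of its inputs modulo $w$, one can write down $\Pi^*$ in polylogarithmic time, leaving the inputs of the second kind unevaluated.
\end{Proposition}
No assumption is made on the size of the inputs or of the output of $\Pi$.
\begin{proof}
Take $d$ and $\nu$ as in \eqref{eq:loss}. Running $\Pi$ modulo $w$ gives the vector $y^{(0)}=(x_g\bmod w)_g$. For $0\le i<\nu$, obtain $z^{(i)}$ from $y^{(i)}$ by replacing the entry at each input $g$ with $x_g\bmod w^{d^{i+1}}$, and let $y^{(i+1)}$ be the refinement of $z^{(i)}$. By Lemma~\ref{Lref}(i) this defines a program $\Pi^*$ of length $s^*=O(\nu sd^2)$, with output $Y^*=y_s^{(\nu)}$. Its inputs are of the stated kinds, since $d^\nu\le dk\le n^2$.

We claim that $y_g^{(i)}\equiv x_g\pmod{w^{d^i}}$ for all $g$. This is true for $i=0$. If it is true for $i$, the same congruences hold for $z^{(i)}$, so the residuals of $z^{(i)}$ are divisible by $w^{d^i}$. By Lemma~\ref{Lref}(ii), $y_g^{(i+1)}\equiv P_g(1)$ modulo $w^{d^{i+1}}$. To the same modulus $P_g(1)\equiv x_g$, because this holds at the inputs. The claim follows, and so $Y^*\equiv Y\pmod{w^k}$.

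Let $\omega=\lceil\log_2w\rceil$. Give weight $\omega$ to the entries of $y^{(0)}$ and weight $j\omega$ to an input $x\bmod w^j$. By Lemma~\ref{Lref}(i) and induction, the entries of $y^{(i)}$ and $z^{(i)}$ have weight at most $d\omega(ds)^i$. Lemma~\ref{Lweight}(i) and \eqref{eq:loss} give $|Y^*|\le 2^H$, where
$$H=s^*d\omega(ds)^\nu\le s^*d^3\omega\,k\,n^{\eta/2}\le kn^\eta .$$
The last step uses that $s^*d^3\omega$ is polylogarithmic.
\end{proof}

\subsection{Reduction of real programs}
\begin{Proposition}\label{Preal}
Fix $a$ and $\eta$. Let $\Pi$ be a program of length $s\le(\log n)^a$ whose inputs all equal $1/2$, and suppose $|x_g|\le2^{(\log n)^a}$ for all $g$. In polylogarithmic time one can find a positive integer $k\le n^{1+\eta}$ and an integer program, with inputs written in binary, whose output $X$ satisfies
$$|x_s-X/2^k|\le2^{-n}.$$
\end{Proposition}
\begin{proof}
Choose a power of two $A\ge1+2^{(\log n)^a}$ with polylogarithmically many bits. Let $B=(4A)^{s+1}$, and define $\beta$ by $2^\beta=2B^3$. Run $\Pi$, rounding the result of each instruction to a multiple of $2^{-\beta}$. By induction the error at line $g$ is at most $(4A)^g2^{-\beta}$. So we obtain, in polylogarithmic time, a vector $z^{(0)}$ which is exact at the inputs and satisfies the case $i=0$ of
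\begin{equation}\label{eq:delta}
|z_g^{(i)}-x_g|\le\delta_i:=B^{-2}2^{-d^i}\qquad(1\le g\le s).
\end{equation}
Here $d$ and $\nu$ are as in \eqref{eq:loss}, with $n$ in place of $k$.

Let $z^{(i+1)}$ be the refinement of $z^{(i)}$. If \eqref{eq:delta} holds for $i$, then $|z_g^{(i)}|\le A$ and the residuals are at most $3A\delta_i$ in modulus. Thus Lemma~\ref{Lref}(iii) applies with $\tau=B\delta_i$. Since $P_g(1)=x_g$ and $\tau^d\le\delta_{i+1}$, we get \eqref{eq:delta} for $i+1$. In particular $|z_s^{(\nu)}-x_s|\le2^{-n}$.

The number $z_s^{(\nu)}$ is the output of a program of length $O(\nu sd^2)$ whose inputs are $0$ and the entries of $z^{(0)}$. Give these entries weight $\beta$. By Lemma~\ref{Lref}(i) and \eqref{eq:loss}, the output has weight $k\le\beta(ds)^\nu\le n^{1+\eta}$. Lemma~\ref{Lweight}(ii) provides the program for $X=2^kz_s^{(\nu)}$.
\end{proof}

\section{Digits of integers given by short programs}\label{Int}
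\begin{Theorem}\label{Tint}
Fix $a$ and $\epsilon>0$. Suppose we are given $n$, an integer $1\le k\le n$, and an integer program with output $X$ whose description, inputs included, takes at most $(\log n)^a$ bits. Then $X/2^k$ can be computed modulo $1$ within $2^{-(\log n)^a}$, deterministically, in time $O(n^{1+\epsilon})$ and polylogarithmic space.
\end{Theorem}
The proof occupies the rest of this section. We may assume that the inputs are nonnegative, writing a negative one as a difference.

\subsection{Long inputs}
The numbers $M$ and $M/v$ of Lemma~\ref{Lsplit} will be too long to store. So will the inputs which Proposition~\ref{Pmod} derives from them. These have the form
\begin{equation}\label{eq:long}
\bigl(\cdots\bigl((M'\bmod w_1^{j_1})\bmod w_2^{j_2}\bigr)\cdots\bigr)\bmod w_t^{j_t},\qquad M'=M(m,p)\ \text{ or }\ M(m,p)/v .
\end{equation}
We call \eqref{eq:long} a {\em long input of depth $t$}, and we store only its parameters $m,p,v,w_i,j_i$.

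\begin{Lemma}\label{Llong}
There is an absolute constant $c\ge1$ with the following property. Fix $t\ge0$, and suppose that $w$ and the parameters in \eqref{eq:long} have at most $m$ bits each. Then the residue of \eqref{eq:long} modulo $w$ can be computed in time $O(m^{c(t+2)})$ and work space $O(\log m)$.
\end{Lemma}
This follows from the fact that division is possible in logarithmic space; see \S\ref{Alog}.

\subsection{The scales}
Choose a rational $\gamma>0$ with $\gamma\le1/2$ and $(3c+3)\gamma\le\epsilon$. Since the harmonic series diverges, there is an $L$ such that
\begin{equation}\label{eq:harm}
1+\gamma\le\gamma\sum_{j=1}^L\frac1j\le1+2\gamma .
\end{equation}
Let $\eta\le\gamma/(2L)$ be the reciprocal of an integer. The numbers $\gamma,L,\eta$ do not depend on $n$. Put $k_0=k$ and
\begin{equation}\label{eq:scales}
m_\ell=\bigl\lceil n^{\gamma/(L-\ell)}\bigr\rceil,\qquad k_{\ell+1}=\left\lceil\frac{2k_\ell n^\eta}{m_\ell}\right\rceil\qquad(0\le\ell<L).
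\end{equation}
For large $n$ we have $4n^\eta\le m_\ell$ and $2m_\ell+1\le n$. Since $\lceil x\rceil\le\max(1,2x)$ for $x>0$,
$$k_{\ell+1}\le\max(1,4k_\ell n^\eta/m_\ell)\le k_\ell .$$
Iterating, and using \eqref{eq:harm}, we find $k_L\le\max(1,4^Ln^{L\eta-\gamma})$. Hence $k_L=1$ for large $n$.

\begin{Note}
A long input created at level $\ell$ will be reduced up to $L-\ell$ times. The exponents in \eqref{eq:scales} are chosen so that Lemma~\ref{Llong} still evaluates it in time $n^{O(\gamma)}$. With equal scales $m_\ell$ the cost would be a fixed power of $n$.
\end{Note}

\subsection{Proof of Theorem \ref{Tint}}
We define a tree with levels $0,\dots,L$. A node at level $\ell$ consists of an integer program and a prime power $w\le n$. It represents the fraction $X/w^{k_\ell}$, where $X$ is the output of its program. The root consists of the given program and $w=2$.

Consider a node at level $\ell<L$, with $w$ a power of the prime $p$. Let $M=M(m_\ell,p)$ and $K=k_{\ell+1}$. Its children are constructed as follows.
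\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item Add the long input $M$, and extend the program to compute $M^KX$.
\item Apply Proposition~\ref{Pmod}. This gives a program for an integer $X^*\equiv M^KX\pmod{w^{k_\ell}}$ with $|X^*|\le2^{k_\ell n^\eta}$.
\item For each $v\in V$, add to the program for $X^*$ the inputs $0,1,w,u_v$ and the long input $M/v$, and extend it to compute $X_v$ by \eqref{eq:Xv}. This program and the prime power $v$ form a child.
\end{enumerate}
The algorithm traverses the tree depth first. At a leaf it runs the program modulo $w$, and adds $(X\bmod w)/w$ to a sum kept modulo $1$.

\smallskip
{\em Accuracy.} By \eqref{eq:M} a node at level $\ell$ has at most $2m_\ell$ children. By \eqref{eq:harm} the tree therefore has $O(n^{1+2\gamma})=O(n^2)$ nodes. By Lemma~\ref{Lsplit}, the fraction at an inner node differs modulo $1$ from the sum of the fractions at its children by at most
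$$\frac{|X^*|}{M^K}\le2^{k_\ell n^\eta-m_\ell k_{\ell+1}}\le2^{-n^\eta}.$$
Since $k_L=1$, the sum over the leaves differs modulo $1$ from the fraction at the root by $O(n^22^{-n^\eta})$. It is enough to round each term to $(\log n)^a+O(\log n)$ binary places.

\smallskip
{\em Space.} Steps (a) and (c) add $O(\log n)$ lines, and step (b) turns a program of polylogarithmic length into another one. There are only $L$ levels, so all programs have polylogarithmic length.

Every input is either a nonnegative integer with polylogarithmically many bits, or a long input. Indeed, if $x$ is of the first kind, so is $x\bmod w^j$. It can be evaluated in polylogarithmic time, because it equals $x$ as soon as $j$ exceeds the length of $x$. If $x$ is a long input, then $x\bmod w^j$ is a long input whose depth is larger by one. A long input introduced in step (a) or (c) at level $\ell$ has $m=m_\ell$, and all the inputs derived from it have depth at most $L-\ell$. Their parameters take $O(\log n)$ bits.

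The traversal stores only the programs along the current branch, the current $v$ at each level, and the running sum. This is polylogarithmic space.

\smallskip
{\em Time.} The programs are never evaluated over $\ZZ$. Long inputs are needed only modulo numbers not exceeding $n$: in step (b), in finding $u_v$, and at the leaves. By Lemma~\ref{Llong}, each such residue costs
$$O\bigl(m_\ell^{c(L-\ell+2)}\bigr)=O(n^{3c\gamma}),$$
where $\ell$ is the level at which the input originated. The elements of $V$ are generated one at a time, by trial division and Legendre's formula for the exponent of a prime in a factorial. This costs $n^{2\gamma}$ times a polylogarithmic factor per node. All remaining work is polylogarithmic per node, if step (c) is charged to the child. The total time is thus $n^{1+2\gamma+3c\gamma}$ times a polylogarithmic factor, which is $O(n^{1+\epsilon})$. \qed

\section{Digits of general rapid numbers}\label{Rapid}
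\begin{Definition}\label{Drapid}
A real number $\alpha$ is {\em rapid} if some algorithm, given $J\ge2$, writes down in time $J^{O(1)}$ a program such that all inputs equal $1/2$, all lines have modulus at most $2^{J^{O(1)}}$, and the output is within $2^{-2^J}$ of $\alpha$. A complex number is rapid if its real and imaginary parts are.
\end{Definition}
Roughly speaking, these are the limits of quadratically convergent iterations which stay in a moderate range. Approximation of constants by short programs was considered, for a different purpose, in \cite{ABKM}. As shown in \S\ref{Aext}, the programs in Definition~\ref{Drapid} may also use reciprocals and square roots of numbers which are not too small.

\begin{Theorem}\label{Tmain}
Let $\alpha$ be a rapid real number. Fix integers $b\ge2$, $a\ge1$ and a real $\epsilon>0$. Given $n$ and integers $0\le t\le an$ and $1\le q\le n^a$, one can compute $2^tb^n\alpha/q$ modulo $1$ within $2^{-(\log n)^a}$, deterministically, in time $O(n^{1+\epsilon})$ and polylogarithmic space.
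\end{Theorem}
The case $t=0$, $q=1$ is \eqref{eq:frac}. The other values are used in \S\ref{Exact}.
\begin{proof}
Let $\eta$ be the reciprocal of an integer, with $(1+\eta)^2\le1+\epsilon$. Put $Y=2^tb^n$ and $N=(a+b+1)n$, so that $|Y|\le2^{N-n}$. The integer $Y$ has a program of length $O(\log n)$.

Use Definition~\ref{Drapid} with $J=O(\log n)$, and the program of \S\ref{Aext} for $1/q$. This gives a program which satisfies the hypotheses of Proposition~\ref{Preal}, for a suitable fixed exponent, and whose output is within $2^{-N}$ of $\alpha/q$. Apply that proposition with $N$ in place of $n$. We obtain $k\le N^{1+\eta}$ and an integer program with output $X$ such that
$$\left|\frac{Y\alpha}q-\frac{YX}{2^k}\right|\le2^{1-N}|Y|\le2^{1-n}.$$
The integer $YX$ has a program with a polylogarithmic description. Apply Theorem~\ref{Tint} to it, with $\lceil N^{1+\eta}\rceil$ in place of $n$, with $\eta$ in place of $\epsilon$, and with a sufficiently large fixed exponent in place of $a$. The time is $O(n^{(1+\eta)^2})$.
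\end{proof}

\begin{Note}
In this proof $Y$ can be any integer of $O(n)$ bits given by a program with a polylogarithmic description, and $\alpha/q$ can be replaced by $b^{-j}$ with $j=O(n)$. Thus $Y/b^j$ can be computed modulo $1$ within the same bounds. For the middle decimal digits of $2^n$, the example of \cite{Croot}, this lowers the space from $n^{2/3+o(1)}$ to polylogarithmic, at the price of a factor $n^\epsilon$ in time.
\end{Note}

\section{When is the digit itself determined?}\label{Exact}
An approximation to $b^n\alpha$ modulo $b$ fails to determine the $n$th digit only if $b^n\alpha$ is very close to an integer. For the classical constants, the distance is known to be at least $2^{-O(n)}$. Scanning $O(n)$ further digits would take too long, so we search for the end of the run by bisection, testing modulo a random prime.

\begin{Proposition}\label{Pexact}
Let $\alpha$ be a rapid real number such that $\operatorname{dist}(Q\alpha,\ZZ)\ge Q^{-\mu}$ for some $\mu$ and all integers $Q\ge2$. Then the conclusion of Theorem~\ref{T1}(ii) holds for $\alpha$.
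\end{Proposition}
\begin{proof}
Let $\xi=b^n\alpha$. By Theorem~\ref{Tmain} with $q=b$, we can compute $\xi$ modulo $b$ within $1/100$. If the result is farther than $1/100$ from $\ZZ$, it determines the digit. Otherwise $\xi=Z+\theta$ with $Z\in\ZZ$ and $|\theta|\le1/50$. We then know $Z\bmod b$, and it remains to find the sign of $\theta$. By hypothesis we can choose $T=O(n)$ with $2^T|\theta|\ge2$.

Pick a random prime $q$ among the integers of binary length $\lceil4\log_2n\rceil$. Testing $(\log n)^3$ random candidates by \cite{AKS} finds one, except with probability $O(n^{-2})$. Computing $\xi$ modulo $q$ within $1/100$ gives $Z\bmod q$. Since $2^t\theta=2^t\xi-2^tZ$, for any $0\le t\le T$ one more application of Theorem~\ref{Tmain} computes $2^t\theta$ modulo $q$ within $1/100$. Let $y_t\in[-q/2,q/2]$ be the result. There are two cases.
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
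\item If $|2^t\theta|\le1$, then $|y_t-2^t\theta|\le1/100$.
\item If $|2^t\theta|>1$, then $|y_t|\ge1/4$, unless $q$ divides the integer nearest to $2^t\theta$.
\end{enumerate}
The integers in (b) are nonzero and at most $2^T$ in modulus, and there are at most $T+1$ of them. Together they have $O(n^2)$ prime factors. So, except with probability $O(n^{-2}\log n)$, the exception in (b) occurs for no $t$.

In that case $|y_0|<1/4\le|y_T|$. Bisection finds, in $O(\log n)$ evaluations, a $t$ with $|y_t|<1/4\le|y_{t+1}|$. By (b) and then (a), $|2^t\theta|\le0.26$. Hence (a) applies to $t+1$, and $\theta$ has the sign of $y_{t+1}$. The factor $\log n$ in the time is absorbed by decreasing $\epsilon$.
\end{proof}

\section{Elementary constants}\label{Elem}
\begin{Theorem}\label{Telem}
The rapid numbers form an algebraically closed subfield of $\CC$. This field contains $\pi$, and it is closed under $\exp$ and under every branch of $\log$.
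\end{Theorem}
The iterations below are those of Brent \cite{Brent} and Salamin \cite{Salamin}. The point to be checked is that they can be run within the range allowed by Definition~\ref{Drapid}. We use the extended programs of \S\ref{Aext} throughout.

\begin{Lemma}\label{Lfield}
The rapid numbers form an algebraically closed field.
\end{Lemma}
\begin{proof}
They form a field by \S\ref{Aext}. A number $\alpha$ algebraic over this field is a simple root of its minimal polynomial $F$. Start Newton's iteration for $F$ at a fixed point of $\mathbb Q(i)$ sufficiently close to $\alpha$. The iterates stay in a fixed disk on which $|F'|$ is bounded below, and the error after $j$ steps is at most $2^{-2^j}$.
\end{proof}

For $a_0,c_0$ in the sector $|\arg z|<\pi/4$, the arithmetic-geometric mean iteration is
$$a_{j+1}=\frac{a_j+c_j}2,\qquad c_{j+1}=\sqrt{a_jc_j},$$
with the principal square root. It preserves this sector and each smaller symmetric one. Let $\rho_j=|a_j-c_j|/|a_j+c_j|$, so that $\rho_0<1$. Since $|\sqrt{a_j}+\sqrt{c_j}|^2\ge|a_j|+|c_j|$,
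\begin{equation}\label{eq:rho}
\rho_{j+1}=\frac{|a_j-c_j|^2}{|\sqrt{a_j}+\sqrt{c_j}|^4}\le\rho_j^2 .
\end{equation}
Thus the two sequences converge locally uniformly to a common analytic limit, $\agm(a_0,c_0)$.

\begin{Lemma}\label{Lpi}
The number $\pi$ is rapid.
\end{Lemma}
\begin{proof}
For $a_0=1$ and $c_0=1/\sqrt2$ we have \cite{Brent,Salamin}
$$\pi=\frac{4\agm(a_0,c_0)^2}{1-\sum_{j\ge1}2^{j+1}(a_j^2-c_j^2)} .$$
Here $a_j,c_j\in[1/2,1]$, and $\rho_j\le2^{-2^j}$ by \eqref{eq:rho}. Stopping after $J+O(1)$ steps gives the required accuracy, with all values $O(2^J)$.
\end{proof}

\begin{Lemma}\label{Llog}
On the disk $|x-1|\le1/2$, the function $\log x$ is approximated uniformly by programs as in Definition~\ref{Drapid}, with $x$ as an additional input.
\end{Lemma}
\begin{proof}
Gauss's formula for the complete elliptic integral, together with the convergent expansion of that integral at its logarithmic singularity, see \cite{DLMF} (19.8.5) and (19.12.1), gives
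\begin{equation}\label{eq:gauss}
\frac\pi{2\agm(1,y)}=\log\frac4y+O\left(|y|^2\log\frac1{|y|}\right)\qquad(y\to0,\ |\arg y|\le\pi/6).
\end{equation}
(The underlying identity extends from $y>0$ by analytic continuation.) With $N=2^J$ it follows that
$$\log x=\frac\pi2\left(\frac1{\agm(1,2^{-N})}-\frac1{\agm(1,2^{-N}x)}\right)+O(N4^{-N}).$$

Let $a_0=1$ and $c_0=2^{-N}x$. The first few $c_j$ are too small for \S\ref{Aext}, so for $j\le J$ we work with $\tilde c_j=2^{N/2^j}c_j$. The iteration becomes
$$\tilde c_0=x,\qquad a_{j+1}=\tfrac12\bigl(a_j+2^{-N/2^j}\tilde c_j\bigr),\qquad\tilde c_{j+1}=\sqrt{a_j\tilde c_j}.$$
The factors $2^{-N/2^j}$ are obtained from $1/2$ by squaring. All terms lie in the sector $|\arg z|\le\pi/6$ and have modulus at most $2$. By induction, $\Re a_j\ge2^{-j}$ and $|\tilde c_j|\ge2^{-j-1}$.

From $c_J=\tilde c_J/2$ on we use the unscaled iteration, for which $\Re a_j\ge2^{-j}$ and $|c_j|\ge2^{-j-2}$. We have
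$$1-\rho_J^2=\frac{4\Re(a_J\overline{c_J})}{|a_J+c_J|^2}\ge2^{-2J-5}.$$
By \eqref{eq:rho}, $O(J)$ further steps give the mean within $4^{-N}$. By \eqref{eq:gauss} its modulus is of order $1/N$, so the total error in $\log x$ is $O(N^24^{-N})$. Every reciprocal and square root has been taken of a number of modulus at least $2^{-O(J)}$, so \S\ref{Aext} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Telem}]
By Lemmas~\ref{Lfield} and \ref{Lpi}, only $\log$ and $\exp$ remain. Suppose that $\mathrm e^\lambda$ is rapid. By Lemma~\ref{Lfield}, so is $\mathrm e^{\lambda/j}$ for every positive integer $j$. For large $j$ this number is within $1/4$ of $1$, and its principal logarithm is $\lambda/j$. By Lemma~\ref{Llog}, $\lambda$ is rapid.

Now let $\alpha$ be rapid. Since $\mathrm e^\alpha=(\mathrm e^{\alpha/j})^j$, we may assume $|\alpha|\le1/10$. Let $y_0=1$ and $y_{j+1}=y_j(1+\alpha-\log y_j)$. Writing $y_j=\mathrm e^\alpha(1+\theta_j)$, we have $|\theta_0|\le0.11$ and
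$$|\theta_{j+1}|=\bigl|(1+\theta_j)(1-\log(1+\theta_j))-1\bigr|\le|\theta_j|^2 .$$
Thus $|y_j-1|\le1/4$ for all $j$, and the convergence is quadratic. By Lemma~\ref{Llog} and \S\ref{Aext}, $\mathrm e^\alpha$ is rapid.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The numbers in question are rapid by Theorem~\ref{Telem}, so (i) follows from Theorem~\ref{Tmain}. The hypothesis of Proposition~\ref{Pexact} says that $\alpha$ is irrational with finite irrationality exponent. This holds for $\pi$ by Mahler's theorem \cite{Mahler}, for $\mathrm e$ by Euler's continued fraction, and for algebraic irrationals by Liouville's inequality. This proves (ii).
\end{proof}

\begin{Note}
Theorem~\ref{Tmain} applies, for example, to the logarithm of any positive rational, to $\pi^2$, $\mathrm e^\pi$, $\mathrm e+\pi$ and $\sin1$. It also applies to $\Gamma(1/4)$, by Gauss's relation $\Gamma(1/4)^2=(2\pi)^{3/2}/\agm(1,\sqrt2)$. We do not know whether Euler's constant or $\zeta(3)$ is rapid.
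\end{Note}

\section{Appendix}
\subsection{Proof of Lemma \ref{Llong}}\label{Alog}
We use the following theorem \cite{CDL,HAB}: the product of a list of integers, and the quotient and remainder of two integers, all written in binary, can be computed deterministically in space logarithmic in the length of the input.

Write the computation as a composition of $t+2$ maps on strings. Each map passes along the list of parameters, with $m$ in unary. The first map produces $M'$. It divides $(2m+1)!$ by $m!^2$, by the power of $p$ given by Legendre's formula, and possibly by $v$. Each of the next $t$ maps replaces the current number $y$ by $y\bmod w_i^{j_i}$. Since $0\le y\le8^m$, the exponent $j_i$ can be replaced by $\min(j_i,3m+1)$. The last map reduces modulo $w$.

All the strings passed on have length $O(m)$. By the theorem just quoted, each map is computed by one of three fixed machines working in logarithmic space, and hence in polynomial time. We compose them without storing the intermediate strings: whenever a machine needs a symbol of its input, the preceding machine is run again until it produces that symbol. The space is $O(\log m)$ for fixed $t$. Each stage multiplies the time by $O(m^c)$, where $c$ depends only on the three machines. \qed

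\subsection{Reciprocals and square roots}\label{Aext}
Let $A\ge2$ be a power of two and let $x\in[1/A,A]$. Put $y=1-x/A$, so that $0\le y\le1-A^{-2}$. By \eqref{eq:dyadic},
$$\frac1A\prod_{i=0}^{j-1}\bigl(1+y^{2^i}\bigr)=\frac{1-y^{2^j}}x .$$
For the square root, let $u_0=1/A$, $\sigma_j=1-xu_j^2$ and $u_{j+1}=u_j(1+\sigma_j/2)$. Then
$$0\le\sigma_0\le1-A^{-3},\qquad\sigma_{j+1}=\tfrac34\sigma_j^2+\tfrac14\sigma_j^3\le\sigma_j^2,\qquad xu_j=\sqrt{x(1-\sigma_j)} .$$
Hence $1/x$ and $\sqrt x$ are computed within $2^{-2^T}$, uniformly on $[1/A,A]$, by programs with inputs $x$ and $1/2$, of length $O(T+\log A)$, all of whose values are $O(A^2)$.

An {\em extended program} may also take reciprocals and square roots, and may use finitely many fixed rapid numbers as inputs. Suppose it has length $s$, that its values are at most $A$ in modulus, and that the arguments of all reciprocals and square roots are at least $1/A$. Replace these operations by the programs above for the interval $[1/(2A),2A]$, and replace the rapid inputs by programs of the same accuracy $2^{-2^T}$.

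Within distance $1/(2A)$ of its exact arguments, each operation has Lipschitz constant at most $8A^2$. By induction, the error at line $g$ is at most $(9A^2)^g2^{-2^T}$, provided that $(9A^2)^s2^{-2^T}\le1/(2A)$. If $s$ and $\log A$ are $J^{O(1)}$, then some $T=J^{O(1)}$ meets this condition and makes the final error at most $2^{-2^{J+1}}$. So extended programs with these bounds may be used in Definition~\ref{Drapid}.

The same argument allows any further operation which is Lipschitz, and is approximated uniformly as in Definition~\ref{Drapid}, on a fixed neighborhood of its arguments. The logarithm of Lemma~\ref{Llog} is an example. Complex numbers are treated as pairs of real ones, using
$$\frac1z=\frac{\overline z}{|z|^2},\qquad\sqrt z=\frac{z+|z|}{\sqrt{2(|z|+\Re z)}}\quad(\Re z>0).$$

\end{document}
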